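\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\overline{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}

\title[Compactness and the Nebenh\"ulle]
{Compact $\delb$-Neumann operators on domains with nontrivial Nebenh\"ulle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 2$ we construct a smoothly bounded pseudoconvex domain in
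$\C^n$ whose $\delb$-Neumann operators are compact and whose closure has no
Stein neighborhood basis. In fact, all functions holomorphic near the closure
extend to one fixed ball about a boundary point. This answers a question raised
by Straube in 2006. Compactness is obtained from a holonomy estimate of the kind
that localizes sections at Bohr-Sommerfeld fibers in geometric quantization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the relation between two properties of a bounded
pseudoconvex domain $\Omega\subset\C^n$ with $C^\infty$ boundary: the
compactness of its $\delb$-Neumann operators, and the existence of small
pseudoconvex neighborhoods of its closure.

The {\it $\delb$-Neumann operator} $N_q$, $1\le q\le n$, is the inverse of
$\delb\,\delb^*+\delb^*\delb$ on square integrable $(0,q)$-forms. If it is
compact, then it is bounded on every Sobolev space $W^s$, $s\ge 0$, by the work
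of Kohn and Nirenberg \cite{KN}. We say that $\Ob$ has a {\it Stein neighborhood
basis} if each of its neighborhoods contains a pseudoconvex one. The interior of
the intersection of all pseudoconvex neighborhoods of $\Ob$ is the
{\it Nebenh\"ulle}. It is called nontrivial if it is larger than $\Omega$, and
in that case there is no Stein neighborhood basis.

The two properties tend to hold or fail together. In \cite{DF}, Diederich and
Forn\ae ss constructed the worm domains, which have nontrivial Nebenh\"ulle when
the winding is large. Barrett \cite{Barrett} and Christ \cite{Christ} showed
that $N_1$ is irregular on them. In the positive direction, Catlin
\cite{Catlin84} showed that his property $(P)$ implies compactness, and Sibony
\cite{Sibony} showed that it gives a Stein neighborhood basis. Compactness of
$N_1$ is equivalent to $(P)$ on convex domains \cite{FS} and on smooth Hartogs
domains in $\C^2$ \cite{CF}. In \cite[Section 2.1]{StraubeICM}, Straube raised
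the question of what compactness itself implies for the existence of a Stein
neighborhood basis.

It was found recently that compactness does not imply $(P)$. In \cite{WYZ},
Wang, Yuan and Zhang gave an example in $\C^3$, and the preprint \cite{NoP}
gives examples in every dimension $n\ge2$. These theorems do not decide the
question above, because the failure of $(P)$ is no obstruction to Stein
neighborhoods. For instance, the domain of \cite{WYZ} is complete Reinhardt, so
its dilates form a Stein neighborhood basis of its closure.

Our approach comes from geometric quantization. In \cite{HY} and
\cite[Section 8]{Hattori}, Hattori and Yamashita, and then Hattori, viewed
sections of the powers of a prequantum line bundle as Fourier modes on its
circle bundle. The connection is flat along the Lagrangian fibers, and the
energy of a mode on a fiber is bounded below in terms of its holonomy. Sections
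of bounded energy are thus driven to the Bohr-Sommerfeld fibers, and this yields
asymptotic compactness. Here $b\Omega$ takes the place of the circle bundle, the
complex tangent distribution is the connection, and the Levi-flat set takes the
place of the Lagrangian fibers. We arrange that no high frequency is
Bohr-Sommerfeld, while the Levi-flat set remains thick enough to obstruct Stein
neighborhoods as in a worm domain.

For Hartogs domains, this use of holonomy is the Aharonov-Bohm mechanism of
Christ and Fu \cite{CF}, from whom we also take the idea of placing extremely
small holes on finer and finer lattices. They showed that the mechanism must
fail on smooth Hartogs domains: the holonomy is abelian, and by the pigeonhole
principle it is almost trivial for infinitely many frequencies. We use instead
the affine group of the line as the structure group. The commutators of $N$
translations with $N$ dilations control $N^2$ dyadic ranges of frequencies, and
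this saving makes a smooth example possible. Transport along complex tangential
curves was used earlier to prove compactness by Straube \cite{Straube04}, and
the role of winding for Stein neighborhoods goes back to \cite{DF,BF}.

We now state the result. Write $\cO(\Ob)$ for the space of functions holomorphic
in some neighborhood of $\Ob$.

\begin{thm}\label{main}
For every $n\ge2$ there are a bounded pseudoconvex domain $\Omega\subset\C^n$
with $C^\infty$ boundary, a compact set $Z\subset\Omega$ and an open ball $B$
centered at a point of $b\Omega$ with the following properties.
\begin{itemize}
\item[(i)] $N_q$ is compact for all $1\le q\le n$.
\item[(ii)] For every $f\in\cO(\Ob)$ there is $\tilde f\in\cO(B)$ such that
$\tilde f=f$ on $B\cap\Omega$ and $\sup_B|\tilde f|\le\sup_Z|f|$.
\end{itemize}
\end{thm}

\begin{cor}\label{maincor}
Let $\Omega$ and $B$ be as in Theorem \ref{main}.
\begin{itemize}
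\item[(i)] Every pseudoconvex open set containing $\Ob$ contains $B$. Hence
$\Omega$ has nontrivial Nebenh\"ulle and $\Ob$ has no Stein neighborhood basis.
\item[(ii)] Some function in $\cO(\Omega)\cap C^\infty(\Ob)$ is not a locally
uniform limit on $\Omega$ of functions in $\cO(\Ob)$. In particular,
$\cO(\Ob)$ is not dense in the Bergman space or in $\cO(\Omega)\cap C(\Ob)$.
\end{itemize}
\end{cor}

Thus neither compactness nor regularity of the $N_q$ in all Sobolev spaces
implies the existence of a Stein neighborhood basis or the Mergelyan
approximation property. By Sibony's theorem our domains fail $(P)$, so Theorem
\ref{main} also strengthens the main theorem of \cite{NoP}.

The plan of the paper is the following. Section \ref{sec_conn} computes the Levi
form of a class of hypersurfaces and describes the associated connection.
Section \ref{sec_domain} constructs the domains. In Section \ref{sec_main} we
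state the results about them and deduce Theorem \ref{main} and Corollary
\ref{maincor}. The holonomy estimate is proved in Section \ref{sec_hol},
compactness in Section \ref{sec_cpt}, and the extension property in Section
\ref{sec_ext}.

\vspace{0.2cm}
\paragraph{\bf Notations}
\begin{itemize}
\item $\Sigma:=\{\zeta=x+iy\in\C/i\Z;\ |x|<10\}$. The operators $\nabla,\Delta$,
the distance $d$ and the area $|\cdot|$ on $\Sigma$ refer to $dx^2+dy^2$.
\item $(\zeta,w,z)$ denotes a point of $\Sigma\times\C\times\C^{n-2}$, which we
embed in $\C^n$ by $(e^{2\pi\zeta},w,z)$. For $n=2$ all terms containing $z$ are
absent. We write $\langle z',z\rangle=\sum z'_\alpha\bar z_\alpha$.
\item For a real function $\varrho$ and a vector $V$ of type $(1,0)$, we put
$\cL_\varrho(V):=4\,\del\delb\varrho(V,\overline V)$.
\item For a function $v(\zeta,t)$, $\|v\|_\zeta$ is the norm of $v(\zeta,\cdot)$
in $L^2(\R)$.
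\end{itemize}

\section{Hypersurfaces and affine connections}\label{sec_conn}

\subsection{The Levi form}
Let $\theta$ be a smooth real function on $\overline\Sigma$. Define real
functions $s,t$ and an operator $P_\theta$ by
\[
s+it:=e^{-i\theta}w,\qquad
P_\theta F:=\Delta F+2(\theta_xF_y-\theta_yF_x)+|\nabla\theta|^2F .
\]
Put $E=e^{\varphi}:=(1-10^{-6}x^2)^{-1}$. On $\Sigma$ we have $1\le E\le1.001$
and $2\cdot10^{-6}\le\varphi''\le3\cdot10^{-6}$. For $V$ of type $(1,0)$, put
\[
\Xi(V):=Vz+(V\varphi-iV\theta)z\in\C^{n-2}.
\]

\begin{lem}\label{lem_levi}
Let $F=F_0(\zeta)+F_1(t)+\kappa E|z|^2$, where $F_0,F_1$ are smooth real
functions and $\kappa$ is a real constant, and let $\varrho=s+F$. At a point of
$\{\varrho=0\}$, the $(1,0)$-vectors $V$ with $V\varrho=0$ are parametrized by
$V\zeta$ and $\Xi(V)$, and they satisfy
\begin{align}
(1-iF_1')Vt&=i\bigl(\del_\zeta F_0+(t-iF_0-iF_1)\del_\zeta\theta\bigr)V\zeta
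+i\kappa E\langle\Xi(V),z\rangle,\label{eq_Vt}\\
\cL_\varrho(V)&=\bigl\{P_\theta F_0+|\nabla\theta|^2(F_1-tF_1')
+(t+FF_1')\Delta\theta\bigr\}|V\zeta|^2\label{eq_levi}\\
&\quad+\kappa\varphi''E|z|^2|V\zeta|^2+4\kappa E|\Xi(V)|^2+4F_1''|Vt|^2.\notag
\end{align}
\end{lem}

\begin{proof}
The first assertion holds because $\del\varrho/\del w\ne0$. Put $p=s+it$ and
$F_2=F-F_1$. From $V\bar w=0$ we get $V\bar p=i\bar p\,V\theta$. Together with
$Vs=-VF_2-F_1'Vt$ and $s=-F$, this gives
\begin{equation}\label{eq_Vt2}
(1-iF_1')Vt=i\bigl(VF_2+(t-iF)V\theta\bigr).
\end{equation}
Since $V(E|z|^2)=E\langle\Xi(V),z\rangle+iE|z|^2V\theta$, we obtain
\eqref{eq_Vt}.

Next, $\delb p=-ip\,\delb\theta$ and $Vp=i\bar p\,V\theta+2iVt$. Evaluating all
Hessians on $(V,\overline V)$, we find
\[
\del\delb p=\bar p\,|V\theta|^2+2Vt\,\overline{V\theta}-ip\,\del\delb\theta .
\]
The real and imaginary parts are $\del\delb s$ and $\del\delb t$. We insert them
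into $\del\delb\varrho=\del\delb s+F_1'\del\delb t+F_1''|Vt|^2+\del\delb F_2$
and use \eqref{eq_Vt2}. The result is
\[
\del\delb\varrho=\del\delb F_2+2\,{\rm Im}(V\theta\,\overline{VF_2})
+|V\theta|^2(F-tF_1')+(t+FF_1')\del\delb\theta+F_1''|Vt|^2 .
\]
The expression
$\del\delb F_*+2\,{\rm Im}(V\theta\,\overline{VF_*})+|V\theta|^2F_*$ equals
$\frac14(P_\theta F_0)|V\zeta|^2$ for $F_*=F_0$. It equals
$E|\Xi(V)|^2+\frac14\varphi''E|z|^2|V\zeta|^2$ for $F_*=E|z|^2$. This proves
\eqref{eq_levi}.
\end{proof}

\subsection{The connection and its holonomy}
Let $\psi$ be another smooth real function on $\overline\Sigma$, and put
\[
\mu:=\Delta\theta,\qquad \nu:=P_\theta\psi .
\]
We use $(\zeta,t)$ as coordinates on the hypersurface $\{s+\psi=0,\ z=0\}$ of
$\Sigma\times\C$. By \eqref{eq_Vt}, its $(1,0)$-tangent line is spanned by
$\frac12(X_1-iX_2)$, where
\begin{gather*}
X_1=\del_x+(a_1+b_1t)\del_t,\qquad X_2=\del_y+(a_2+b_2t)\del_t,\\
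a=a_1dx+a_2dy:=(\psi_y+\theta_x\psi)dx+(\theta_y\psi-\psi_x)dy,\\
b=b_1dx+b_2dy:=\theta_ydx-\theta_xdy .
\end{gather*}
This is a connection on $\Sigma\times\R\to\Sigma$ whose structure group is the
affine group of $\R$. Its curvature is given by
\begin{equation}\label{eq_curv}
db=-\mu\,dx\wedge dy,\qquad da+a\wedge b=-\nu\,dx\wedge dy .
\end{equation}
Assume $|a|\le1$ and $|b|\le2$. The parallel transport $T_\gamma$ along a path
$\gamma$ is obtained by solving $dt=a+tb$ along $\gamma$. We put
$\|Xv\|_\zeta^2:=\|X_1v\|_\zeta^2+\|X_2v\|_\zeta^2$.

\begin{lem}\label{lem_hol}
Let $\gamma$ be a piecewise smooth path of length $\ell\le1/10$.
\begin{itemize}
\item[(i)] $T_\gamma(t)=\lambda t+\sigma$ with $|\log\lambda|\le2\ell$ and
$|\sigma|\le2\ell$.
\item[(ii)] Let $\gamma$ be the positively oriented boundary of a round disc
$\mathbb D$. Then $\lambda=\exp(-\int_{\mathbb D}\mu)$. If $\nu\ge0$ and
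$|\mu|\le\ve\le1$ on $\mathbb D$, then
$\sigma=-(1+O(\ell))\int_{\mathbb D}\nu+O(\ve)$.
\item[(iii)] If $\gamma$ is a loop based at $\zeta$, and $v$ is a smooth function
of $\zeta$ with values in the Schwartz space of $\R$, then
\[
\|v(\zeta,T_\gamma(\cdot))-v(\zeta,\cdot)\|_{L^2(\R)}
\le2\int_\gamma\|Xv\|_{\zeta'}\,|d\zeta'| .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta$ be the primitive of $b$ along $\gamma$ that vanishes at the initial
point. Then $\lambda=\exp\int_\gamma b$ and
$\sigma=\lambda\int_\gamma e^{-\beta}a$. This gives (i) and, by \eqref{eq_curv},
the first part of (ii).

If $|\mu|\le\ve$, the Poincar\'e lemma gives $b=dU+O(\ve)$ on $\mathbb D$, where
$U$ vanishes at the base point and so $U=O(\ell)$. By Stokes' theorem and
\eqref{eq_curv},
\[
\sigma=\int_\gamma e^{-U}a+O(\ve)
=\int_{\mathbb D}e^{-U}(da+a\wedge b)+O(\ve)
=-\int_{\mathbb D}e^{-U}\nu+O(\ve).
\]
For (iii), differentiate $v$ along the horizontal lifts of $\gamma$, and apply
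Minkowski's inequality and (i).
\end{proof}

\subsection{Two standard facts}
Let $\Omega\subset\C^n$ be bounded and pseudoconvex, with a smooth defining
function $\varrho$. Let $\mathcal D$ be the space of $(0,1)$-forms in
${\rm dom}\,\delb^*$ that are smooth on $\Ob$, and put
$Q(u)=\|\delb u\|^2+\|\delb^*u\|^2$. To $u=\sum u_jd\bar z_j\in\mathcal D$,
written in the Euclidean coordinates of $\C^n$, we associate the field
$V_u=\sum u_j\del/\del z_j$. It satisfies $V_u\varrho=0$ on $b\Omega$.

\begin{fact}[{see \cite[Chapters 2--4]{StraubeBook}}]\label{fact_neumann}
\mbox{}
\begin{itemize}
\item[(i)] $N_1$ is compact if every sequence in $\mathcal D$ that has bounded
$Q$ and tends to $0$ weakly in $L^2$ tends to $0$ in $L^2$. If $N_1$ is compact,
then so is $N_q$ for all $q\ge1$.
\item[(ii)] For $u\in\mathcal D$,
$\ \|u\|^2+\sum_j\|\delb u_j\|^2+\int_{b\Omega}\cL_\varrho(V_u)\le CQ(u)$.
\item[(iii)] For $v\in C^\infty(\Ob)$,
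$\ \|v\|_{W^{1/2}}\le C(\|\delb v\|+\|v\|_{L^2(b\Omega)})$. If $v=0$ on
$b\Omega$, then $\|v\|_{W^1}\le C\|\delb v\|$.
\end{itemize}
\end{fact}

\begin{fact}[{E.~E.~Levi; see \cite[Chapter II]{Range}}]\label{fact_levi}
Let $\varrho$ be a smooth real function near $p\in\C^n$ with $\varrho(p)=0$ and
$d\varrho(p)\ne0$. Suppose that $\cL_\varrho(V)<0$ for some $V$ at $p$ with
$V\varrho=0$. Then there are arbitrarily small embedded analytic discs centered
at $p$ whose other points lie in $\{\varrho<0\}$. Every function holomorphic on
$\{\varrho<0\}$ near $p$ extends to a neighborhood of $p$.
\end{fact}

\section{Construction of the domains}\label{sec_domain}

\subsection{Closing up the hypersurface}
Let $\chi$ be the smooth function on $\R$ with $\chi=0$ on $(-\infty,0]$ and
$\chi''(\tau)=e^{-1/\tau}$ for $\tau>0$. Then $\chi'\le\tau\chi''$ and
$\chi\le\tau\chi'$ for $\tau\ge0$. Put $\chi_1(x)=\chi(|x|-5)$,
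$\chi_2(t)=\chi(|t|-1)$ and
\begin{align*}
\rho&:=s+\psi+\chi_1(x)+\chi_2(t)+E|z|^2,\\
\Lambda&:=\nu+\chi_1''+\chi_2''+|z|^2,\\
\cB&:=\{|x|\le5,\ |t|\le1,\ z=0,\ \rho=0\}.
\end{align*}

\begin{prop}\label{prop_domain}
There are $\eta,\ve_0\in(0,10^{-3}]$ and $C>0$ with the following property. If
\begin{equation}\label{eq_adm}
\|\theta-x\|_{C^3}+\|\psi\|_{C^3}\le\ve_0,\qquad 3|\mu|\le\nu,
\end{equation}
then there is a bounded pseudoconvex domain $\Omega$ with $C^\infty$ boundary
such that:
\begin{itemize}
\item[(i)] $\Omega$ coincides with $\{\rho<0\}$ in
$\cU:=\{|x|<5+\eta,\ |t|<1+\eta,\ |z|<\eta,\ |\rho|<\eta\}$;
\item[(ii)] $b\Omega$ is strictly pseudoconvex outside $\cB$;
\item[(iii)] at points of $b\Omega\cap\cU$, if $V\rho=0$ then
\begin{equation}\label{eq_comp}
C^{-1}\cL_\rho(V)\le\Lambda|V\zeta|^2+|\Xi(V)|^2\le C\cL_\rho(V).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
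Put $\eta_0=10^{-3}$. We first prove \eqref{eq_comp} on the part of $\{\rho=0\}$
where $|x|\le5+\eta_0$, $|t|\le1+\eta_0$ and $|z|\le\eta_0$. Apply Lemma
\ref{lem_levi} with $F_0=\psi+\chi_1$, $F_1=\chi_2$ and $\kappa=1$. We have
$|t+F\chi_2'|\le2$, and therefore
\[
\nu+(t+F\chi_2')\mu\ge\tfrac13\nu,\qquad
P_\theta\chi_1\ge\tfrac12\chi_1'',\qquad
|\nabla\theta|^2(\chi_2-t\chi_2')\ge-4\eta_0\chi_2''.
\]
Where $\chi_2''\ne0$ we have $|t|\ge1$. There \eqref{eq_Vt} gives
$|Vt|\ge\frac13|V\zeta|-10^{-2}|\Xi(V)|$, so that
$4|Vt|^2\ge\frac15|V\zeta|^2-10^{-3}|\Xi(V)|^2$. Inserting these bounds into
\eqref{eq_levi}, we get the second inequality of \eqref{eq_comp}. The first one
is immediate from \eqref{eq_Vt} and \eqref{eq_levi}.

Now take $(\theta,\psi)=(x,0)$, which satisfies \eqref{eq_adm}, and write
$\rho^0,\cB^0$ for the corresponding $\rho,\cB$. As a function of $(x,s,t,z)$,
$\rho^0$ is convex, because $1/E$ is positive and concave. The function
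\[
R_2:=\Bigl(\frac{x}{5+\eta_0}\Bigr)^{2m}
+\Bigl(\frac{s^2+t^2}{(1+\eta_0)^2}\Bigr)^{m}
+\frac{|z|^2}{\eta_0^2}+\frac{x^2+s^2+t^2}{100}-1
\]
is convex in the same variables. It is strictly plurisubharmonic, since
$s^2+t^2=|w|^2$. Fix $m$ so large that $R_2<0$ on $\cB^0$. By the first step,
$\{\rho^0=0\}$ is strictly pseudoconvex along the compact set
$\{\rho^0=R_2=0\}$. Hence $R_1:=e^{A\rho^0}-1$ is strictly plurisubharmonic near
this set if $A$ is large.

Put $R=\frac12(R_1+R_2)+h(R_1-R_2)$, where $h$ is smooth and convex and
$h(\tau)=|\tau|/2$ for $|\tau|\ge\delta$. This regularized maximum is convex in
$(x,s,t,z)$. Let $\delta$ be small. Then $R=R_1$ near $\cB^0$, and $R$ takes
negative values. So $\Omega^0:=\{R<0\}$ is a smoothly bounded domain,
diffeomorphic to the product of a circle and a convex domain. The points of
$b\Omega^0$ with $|R_1-R_2|\le\delta$ are close to $\{\rho^0=R_2=0\}$, and $R$
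is strictly plurisubharmonic there. Near any other point of $b\Omega^0$, $R$
equals $R_1$ or $R_2$. Thus $b\Omega^0$ is strictly pseudoconvex outside
$\cB^0$. Choose $\eta\le\eta_0$ such that $R=R_1$ on the set $\cU$ associated
with $(x,0)$.

For a general pair, put $\Omega:=\{R(x,s+\psi,t,z)<0\}$. Then (i) and (iii)
hold, and (iii) gives pseudoconvexity and (ii) in $\cU$. Moreover $\Omega$ is
the image of $\Omega^0$ under the diffeomorphism
$w\mapsto e^{i\theta}(e^{-ix}w-\psi)$, which is $C^2$-close to the identity.
Therefore $b\Omega\setminus\cU$ is strictly pseudoconvex if $\ve_0$ is small.
\end{proof}

Note that $\ve_0$ can be decreased without changing $\eta$.

\subsection{The holes}\label{subsec_holes}
Fix a large integer $j_0\ge10$. For $j\ge j_0$, put
\[
d_j=2^{-5j},\quad \delta_j=2^{4-2j},\quad r_j=\exp(-2^{11j}),\quad
K_j=2^{12j},\quad N_j=2^{6j+6}.
\]
The {\it holes of level $j$} are the open discs of radius $r_j$ whose centers
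have coordinates in $d_j(\Z+\frac12)$ and satisfy $|x|<6$. There are
$12\cdot2^{10j}$ of them, and they are pairwise disjoint. For $j<j'$, the
coordinates of a center of level $j$ lie in $d_{j'}\Z$. Hence
\begin{equation}\label{eq_sep}
\text{centers of levels $j<j'$ are at distance at least $d_{j'}/2$.}
\end{equation}
Let $H$ be the union of all holes, and put $W:=\{|x|\le5\}\setminus H$.

The {\it cells of level $j$} are the closed squares of the grid
$\delta_j(\Z+i\Z)$ that lie in $\{|x|\le6\}$. Each cell contains $4N_j$ holes of
level $j$. For $0\le l,m<N_j$, put
\[
\alpha_{j,m}:=2^{-K_j/2-N_jm},\qquad \beta_{j,l}:=2^{-K_j/2-l}.
\]
To each hole $D$ of level $j$ we assign a pair $(\mu_D,\nu_D)$. It is either
$(0,\alpha_{j,m})$ for some $m$ (a {\it translation hole}) or
$(\beta_{j,l},3\beta_{j,l})$ for some $l$ (a {\it dilation hole}). We do this so
that all $2N_j$ pairs occur in every cell of level $j$.

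Fix $\Phi\in C^\infty(\C)$ of integral $1$, positive on the open unit disc and
zero elsewhere. If $D$ has center $c_D$ and radius $r_j$, put
$\Phi_D(\zeta)=r_j^{-2}\Phi((\zeta-c_D)/r_j)$. Define
\[
\mu:=\sum_D\mu_D\Phi_D,\qquad \nu:=\sum_D\nu_D\Phi_D .
\]
The contribution of level $j$ has $C^k$-norm at most
$C_k2^{-K_j/2}r_j^{-2-k}$. In particular,
\begin{equation}\label{eq_small}
\text{the contribution of level $j$ to $\mu$ and $\nu$ is at most $C2^{-K_j/4}$.}
\end{equation}
Since $\log r_j^{-1}=2^{-j}K_j$, the functions $\mu,\nu$ are smooth, and they
tend to $0$ in every $C^k$ as $j_0\to\infty$. We have $0\le3\mu\le\nu$ and
$\{\nu>0\}=H$.

We now choose $\theta$ and $\psi$ so that they produce these $\mu$ and $\nu$.
Solve $\Delta\theta=\mu$ with $\theta=x$ on $\del\Sigma$. The operator
$P_x=\del_x^2+(\del_y+1)^2$ has the Dirichlet eigenvalues
\[
(1+2\pi im)^2-(\pi l/20)^2\qquad(m\in\Z,\ l\ge1),
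\]
and none of them is zero. Hence the Dirichlet problem for $P_x$ is uniquely
solvable, with Schauder and $W^{2,p}$ estimates. The same holds for $P_\theta$,
with uniform constants, when $j_0$ is large. Solve $P_\theta\psi=\nu$ with
$\psi=0$ on $\del\Sigma$. For any given $\ve_0$, the smooth pair $(\theta,\psi)$
satisfies \eqref{eq_adm} if $j_0$ is large. From now on, $\Omega$ is the domain
given by Proposition \ref{prop_domain} for this pair.

\section{Main results and outline of the proof}\label{sec_main}

We prove two theorems about $\Omega$, both for sufficiently large $j_0$.

\begin{thm}\label{thm_cpt}
The operator $N_1$ on $\Omega$ is compact.
\end{thm}

\begin{thm}\label{thm_ext}
There are a compact set $Z\subset\Omega$ and a ball $B$ centered at a point of
$b\Omega$ for which Theorem \ref{main} {\rm (ii)} holds.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{maincor}]
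Theorem \ref{main} follows from these two theorems and Fact
\ref{fact_neumann} (i).

Let $U\supset\Ob$ be a pseudoconvex open set. The germ at the center of $B$ of
any function in $\cO(U)$ extends to $B$. Since the components of $U$ are domains
of holomorphy, $B\subset U$. This proves Corollary \ref{maincor} (i).

If $f_k\in\cO(\Ob)$ converge locally uniformly on $\Omega$, then the $\tilde f_k$
converge uniformly on $B$. So the limit extends holomorphically from
$B\cap\Omega$ to $B$. On the other hand, every smoothly bounded pseudoconvex
domain carries a holomorphic function, smooth up to the boundary, that extends
across no boundary point \cite{Catlin80,HS}. This proves (ii).
\end{proof}

The two theorems make opposite demands on the holes. Theorem \ref{thm_ext} needs
them to be few and small, in the sense that
\[
\sum_D\frac1{\log({\rm radius\ of\ }D)^{-1}}=12\sum_{j\ge j_0}2^{-j}
\]
is small. Theorem \ref{thm_cpt} needs them to produce nontrivial holonomy at
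every high frequency. This is expressed by the next proposition, in which
\[
\cE(v):=\int_\Sigma\bigl(\|v\|_\zeta^2+\|Xv\|_\zeta^2\bigr)\,dx\,dy .
\]

\begin{prop}\label{prop_hol}
There is a sequence $\epsilon_k\to0$ with the following property. Let $v$ be a
smooth function on $\overline\Sigma$ with values in the Schwartz space of $\R$,
whose Fourier transform in $t$ is supported in
$\{2^{k-1}\le|\tau|\le2^{k+1}\}$. Then
\[
\int_W\|v\|_\zeta^2\,dx\,dy\le\epsilon_k\,\cE(v).
\]
\end{prop}

It remains to prove Proposition \ref{prop_hol} and Theorems \ref{thm_cpt} and
\ref{thm_ext}.

\section{Estimates by the holonomy}\label{sec_hol}

\subsection{Sets of small area}

\begin{lem}\label{lem_area}
For every measurable $Y\subset\Sigma$ we have
$\int_Y\|v\|_\zeta^2\le C|Y|^{1/2}\cE(v)$. The same holds, with the same $C$, if
$a$ is replaced by any other smooth real $1$-form.
\end{lem}

\begin{proof}
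Integration by parts in $t$ gives
$\del_x\|v\|_\zeta^2=2\,{\rm Re}\int_\R\bar v\,X_1v\,dt+b_1\|v\|_\zeta^2$, and
similarly for $\del_y$. Hence the $W^{1,1}(\Sigma)$-norm of
$\zeta\mapsto\|v\|_\zeta^2$ is at most $C\cE(v)$. Now use the embedding
$W^{1,1}(\Sigma)\subset L^2(\Sigma)$ and the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Commutator loops}
Let $k$ be large, and define $j$ by $K_j\le k<K_{j+1}$. Since $K_{j+1}=N_j^2$,
we can write $k=K_j+l+N_jm$ with $0\le l,m<N_j$. Then
$\alpha:=\alpha_{j,m}$ and $\beta:=\beta_{j,l}$ satisfy
\begin{equation}\label{eq_ab}
\alpha\beta=2^{-k},\qquad 2^{-k}\le\alpha,\beta\le2^{-K_j/2}.
\end{equation}
Below, $o(1)$ refers to $k\to\infty$ and is uniform in all other choices.

Call a hole {\it large} if its level is less than $j$ and its radius exceeds
$d_j/4$. Call a cell $S\subset\{|x|\le5\}$ of level $j$ {\it good} if it meets no
large hole. In a good cell $S$, choose the center $c_0$ of a translation hole of
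level $j$ with pair $(0,\alpha)$, and the center $c_1$ of a dilation hole of
level $j$ with pair $(\beta,3\beta)$.

Put $\ell=d_{j+1}/10$. The disc of radius $3\ell$ about $c_0$ or $c_1$ lies in
$S$. By \eqref{eq_sep}, it meets no hole of level at most $j+1$ other than the
chosen one. By \eqref{eq_small}, the levels greater than $j+1$ contribute at
most $C2^{-K_{j+2}/4}=O(2^{-2k})$ to $\mu$ and $\nu$.

Divide $S$ into $(\delta_j/\ell)^2$ squares of side $\ell$. Let $S'$ be one of
them, with center $\zeta'$. For $p=0,1$, let $\gamma_p$ be the loop that goes
along a segment from $\zeta'$ to $c_p+2\ell$, then once around the circle of
radius $2\ell$ about $c_p$ in the positive direction, and then back along the
segment. Let $\gamma$ be the loop that traverses $\gamma_1$, $\gamma_0$,
$\gamma_1^{-1}$, $\gamma_0^{-1}$ in this order. It consists of eight segments
and four circles, and its length is at most $20\delta_j$.

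\begin{lem}\label{lem_comm}
For every $\xi\in S'-\zeta'$, the holonomy of the translated loop $\gamma+\xi$
is a translation $t\mapsto t+\sigma$ with $|\sigma|=2^{-k}(1+o(1))$.
\end{lem}

\begin{proof}
Since $|\xi|<\ell$, the translated circle about $c_p$ surrounds the chosen hole
and stays within $3\ell$ of $c_p$. Write
$T_{\gamma_p+\xi}(t)=\lambda_pt+\sigma_p$. This map is the holonomy of the
circle, conjugated by the transport along a segment. Conjugation by
$t\mapsto\lambda't+\sigma'$ changes $t\mapsto\lambda t+\sigma$ into
$t\mapsto\lambda t+(\sigma+(\lambda-1)\sigma')/\lambda'$. Hence Lemma
\ref{lem_hol} (i), (ii) and \eqref{eq_ab} give
\begin{align*}
\lambda_0-1&=O(2^{-2k}),&\sigma_0&=-\alpha(1+o(1)),\\
\lambda_1-1&=-\beta(1+o(1)),&\sigma_1&=O(1).
\end{align*}
The commutator of these two affine maps is the translation by
\[
\frac{(\lambda_0-1)\sigma_1-(\lambda_1-1)\sigma_0}{\lambda_0\lambda_1}
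=-\alpha\beta(1+o(1))+O(2^{-2k}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop_hol}}
We may assume that $k$ is large, since $\epsilon_k=1$ is always admissible. For
$\sigma$ as in Lemma \ref{lem_comm} and $2^{k-1}\le|\tau|\le2^{k+1}$, we have
$0.4\le|\sigma\tau|\le2.4$, so $|e^{i\sigma\tau}-1|\ge1/3$. Parametrize $\gamma$
by the arc length $u$. Plancherel's theorem, Lemma \ref{lem_hol} (iii) and the
Cauchy-Schwarz inequality give
\[
\|v\|_{\zeta'+\xi}^2\le C\delta_j\int\|Xv\|_{\gamma(u)+\xi}^2\,du
\qquad(\xi\in S'-\zeta').
\]
We integrate in $\xi$. The translated loops lie in the square $3S$ that is
concentric with $S$ and has side $3\delta_j$. The part of $\gamma$ in any square
of side $\ell$ has length at most $C\ell$. By Fubini's theorem,
\[
\int_{S'}\|v\|_\zeta^2\le C\delta_j\ell\int_{3S}\|Xv\|_\zeta^2 .
\]
We sum over the squares $S'\subset S$ and then over the good cells. The squares
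$3S$ have bounded overlap, and $\delta_j^3/\ell=C2^{-j}$. Therefore
\[
\sum_{S\ {\rm good}}\int_S\|v\|_\zeta^2\le C2^{-j}\cE(v).
\]

A large hole of level $j'$ satisfies $2^{11j'}<5j+2$, so there are at most $Cj$
large holes. A point of $W$ in a cell that is not good lies within $2\delta_j$
of the boundary circle of one of them. These points form a set of area at most
$Cj\delta_j$. By Lemma \ref{lem_area}, the proposition holds with
$\epsilon_k=Cj2^{-j}$. \qed

\section{Compactness}\label{sec_cpt}

In this section we prove Theorem \ref{thm_cpt}. Take a sequence in $\mathcal D$
that has bounded $Q$ and tends to $0$ weakly. We denote its terms by $u$,
suppressing the index, and constants do not depend on this index. By Fact
\ref{fact_neumann} (i), we must show that $u\to0$ in $L^2$.

\subsection{Preparation}
By Fact \ref{fact_neumann} (ii), (iii) and Rellich's theorem,
\begin{equation}\label{eq_strict}
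\omega u\to0\quad\text{in }L^2
\end{equation}
for every smooth function $\omega$ whose support contains no weakly pseudoconvex
boundary point. After multiplying $u$ by a cutoff function equal to $1$ near
$\cB$, we may therefore assume that $u$ is supported in a fixed compact subset
of $\cU$.

Put $V=V_u$ and $v:=V\zeta$. The functions $v$, $\Xi(V)$ and $V\rho$ are linear
combinations of the coefficients of $u$ with smooth coefficients, and
conversely. Hence their $\delb$-derivatives are bounded in $L^2$. On $b\Omega$
we have $V\rho=0$, and \eqref{eq_comp} gives
\begin{equation}\label{eq_bdry}
\int_{b\Omega}\bigl(\Lambda|v|^2+|\Xi(V)|^2\bigr)\le C .
\end{equation}
By Fact \ref{fact_neumann} (iii), $V\rho$ and $\Xi(V)$ are bounded in $W^{1/2}$,
so they tend to $0$ in $L^2$. Since $\Lambda\ge|z|^2$, we also get
\begin{equation}\label{eq_v}
\|v\|+\|\delb v\|+\|\rho v\|_{W^1}+\|zv\|_{W^{1/2}}\le C .
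\end{equation}
It remains to show that $v\to0$. Let $L$ be the $(1,0)$-field on $\cU$ with
$L\zeta=1$, $Lz=0$ and $L\rho=0$.

\begin{lem}\label{lem_max}
We have $\|Lv\|\le C$.
\end{lem}

\begin{proof}
Since $L$ is tangent to $b\Omega$, integration by parts gives
\[
\|Lv\|^2\le\|\overline Lv\|^2+\bigl|([L,\overline L]v,v)\bigr|
+C\|v\|\bigl(\|Lv\|+\|\overline Lv\|\bigr).
\]
The $(0,1)$-part of $[L,\overline L]$ is controlled by $\|\delb v\|$. Its
$(1,0)$-part $Y$ satisfies $Y\rho=\frac14\cL_\rho(L)$, so the divergence theorem
gives
\[
|(Yv,v)|\le C\int_{b\Omega}\cL_\rho(L)|v|^2+C\|v\|\bigl(\|v\|+\|\delb v\|\bigr).
\]
We have $|\Xi(L)|\le C|z|$, hence $\cL_\rho(L)\le C\Lambda$ by \eqref{eq_comp}.
Now apply \eqref{eq_bdry} and \eqref{eq_v}.
\end{proof}

\subsection{Estimates near the edges of $\cB$}

\begin{lem}\label{lem_edge}
For $0<\ve<1/10$, the integral of $|v|^2$ over the set where
$\bigl||x|-5\bigr|\le\ve$ or $\bigl||t|-1\bigr|\le\ve$ is at most $C\ve$.
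\end{lem}

\begin{proof}
We have $Lx=1/2$. Applying \eqref{eq_Vt} to the level sets of $\rho$, we see
that $|Lt|\ge1/4$ on $\cU\cap\{|t|\ge9/10\}$. Choose a smooth function $h(t)$
with $h'\ge0$, $|h|\le4\ve$, and $h'=1$ where $\bigl||t|-1\bigr|\le\ve$.
Integrating by parts along $L$ and using Lemma \ref{lem_max}, we get
\[
\int_\Omega h'(t)|Lt|^2|v|^2=\int_\Omega L(h(t))\,\overline{Lt}\,|v|^2\le C\ve .
\]
The same argument applies to $x$.
\end{proof}

By \eqref{eq_strict}, $v\to0$ on the set where $|x|\ge5+\ve$ or $|t|\ge1+\ve$.
In view of Lemma \ref{lem_edge}, it suffices to prove that $\omega v\to0$ for
each smooth function $\omega(x,t)$ with compact support in
$\{|x|<5,\ |t|<1\}$. We replace $v$ by $\omega v$. The bounds \eqref{eq_v} and
Lemma \ref{lem_max} remain valid.

\subsection{Proof of Theorem \ref{thm_cpt}}
We use the coordinates $(\zeta,t,z,\rho)$, with $-\eta<\rho\le0$, and their
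Lebesgue measure. We extend $v$ by zero to all $(\zeta,t)\in\Sigma\times\R$. Put
$\vartheta:=|\rho|+|z|^2$. On the support of $v$ we have $\chi_1=\chi_2=0$. So
\eqref{eq_Vt}, with $F_0$ equal to $\psi$ minus the value of $\rho$, shows that
\[
L=\tfrac12(X_1'-iX_2'),\qquad X_p'=X_p+e_p\del_t\quad(p=1,2),
\]
where the $e_p$ are real, do not depend on $t$, and satisfy
$|e_p|\le C\vartheta$. Thus $\|X_p'v\|\le C$.

\smallskip
\noindent{\bf (I) Over the holes.}
Let $H'\subset H$ be compact. By \eqref{eq_comp}, the points of
$b\Omega\cap\cU$ over $H$ are strictly pseudoconvex. So
$\int_{\zeta\in H'}|v|^2\to0$ by \eqref{eq_strict}. Lemma \ref{lem_area},
applied to $X'_1,X'_2$ for each $(z,\rho)$, gives
$\int_{\zeta\in H\setminus H'}|v|^2\le C|H\setminus H'|^{1/2}$. Since $H'$ is
arbitrary,
\begin{equation}\label{eq_H}
\int_{\zeta\in H}|v|^2\to0 .
\end{equation}

\smallskip
\noindent{\bf (II) High frequencies.}
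Choose a real function $\Psi\in C_c^\infty(\{1/2<|\tau|<2\})$ such that
$\sum_{k\in\Z}\Psi(2^{-k}\tau)^2=1$ for $\tau\ne0$. Put $D_t=-i\del_t$ and
$v_k=\Psi(2^{-k}D_t)v$. The commutator $[X_p',\Psi(2^{-k}D_t)]$ equals
$-b_p\tilde\Psi(2^{-k}D_t)$, where $\tilde\Psi(\tau)=\tau\Psi'(\tau)$. Hence
\begin{equation}\label{eq_LP1}
\sum_k\bigl(\|v_k\|^2+\|X_1'v_k\|^2+\|X_2'v_k\|^2\bigr)\le C .
\end{equation}
By \eqref{eq_v} we also have
\begin{equation}\label{eq_LP2}
\sum_k2^k\int\vartheta|v_k|^2
\le C\|v\|\,\|\del_t(\rho v)\|+C\bigl\||D_t|^{1/2}(zv)\bigr\|^2\le C .
\end{equation}

Fix $M\ge1$ and a large integer $k_0$. If $(z,\rho)$ satisfies
$2^k\vartheta\le M$, then $\|(X_p-X_p')v_k\|_\zeta\le CM\|v_k\|_\zeta$. For
these $(z,\rho)$ we apply Proposition \ref{prop_hol} to $v_k$ and use
\eqref{eq_LP1}. For the remaining $(z,\rho)$ we use \eqref{eq_LP2}. We obtain
\begin{equation}\label{eq_high}
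\sum_{k\ge k_0}\int_{\zeta\in W}|v_k|^2
\le CM^2\sup_{k\ge k_0}\epsilon_k+\frac CM .
\end{equation}

\smallskip
\noindent{\bf (III) Low frequencies.}
Put $\Psi_0(\tau)=1-\sum_{k\ge k_0}\Psi(2^{-k}\tau)^2$, which is smooth with
compact support, and put $v_{\rm low}=\Psi_0(D_t)v$. Each of
$\del_{\bar\zeta}$, $\del_{\bar z_\alpha}$ and $\del_\rho$ differs from a
$(0,1)$-field by a smooth multiple of $\del_t$. Applied to $v$, each of them
therefore gives a function $v'+\del_tv''$ with $v',v''$ bounded in $L^2$. The
operator $\Psi_0(D_t)\del_t$ is bounded, so these derivatives of $v_{\rm low}$
are bounded in $L^2$, and so is $\del_tv_{\rm low}$.

Since $v_{\rm low}$ has compact support in $(\zeta,z)$, its $\del_\zeta$- and
$\del_{z_\alpha}$-derivatives have the same norms as its $\del_{\bar\zeta}$- and
$\del_{\bar z_\alpha}$-derivatives. Thus $v_{\rm low}$ is bounded in $W^1$. It
tends to $0$ weakly, so it tends to $0$ in $L^2(\{|t|\le1\})$.

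\smallskip
By Plancherel's theorem in $t$,
\[
\int_{\zeta\in W}|v|^2=\sum_{k\ge k_0}\int_{\zeta\in W}|v_k|^2
+\int_{\zeta\in W}\bar v\,v_{\rm low}.
\]
The last term tends to $0$ by (III), because $v$ is supported in $\{|t|\le1\}$.
Together with \eqref{eq_H}, this shows that $\limsup\|v\|^2$ is at most the right
side of \eqref{eq_high}. We let $k_0\to\infty$ and then $M\to\infty$, and
conclude that $v\to0$. \qed

\section{Extension of holomorphic functions}\label{sec_ext}

To prove Theorem \ref{thm_ext}, we push a family of hypersurfaces with a
negative Levi direction out of $\Omega$ through $\cB$. They must avoid the holes
on which $\nu$ is not negligible, and which holes these are depends on the
function to be extended. The point is that the height reached does not. The
constants $t_0$, $\lambda_0$ and $\ve_0$ below are chosen before $j_0$.

\subsection{Subsolutions vanishing on the holes}

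\begin{lem}\label{lem_sub}
If $j_0$ is large, there is $r\in[1/10,1/5]$ with the following property. For
every $J\ge j_0$ there is a continuous function $g=g_J$ on $\{|x|\le5\}$, with
$0\le g\le2$, such that:
\begin{itemize}
\item[(i)] $g=0$ near $\{|x|=5\}$ and on the holes of level at most $J$;
\item[(ii)] on $\{g>0\}$, $g$ is smooth and
$P_\theta g\ge(1+|\nabla g|^2)/60$;
\item[(iii)] $g\ge4/3$ on the circle $\{|\zeta|=r\}$.
\end{itemize}
\end{lem}

\begin{proof}
For each $c\in\{|x|\le6\}$ there is a function $\Gamma_c$ on
$\Sigma\setminus\{c\}$ with
\[
P_\theta\Gamma_c=0,\qquad |\Gamma_c+\log d(\cdot,c)|\le C_1,\qquad
\Gamma_c\ge-C_1,
\]
where $C_1$ does not depend on $c$ or $j_0$. Indeed, cut off $-\log d(\cdot,c)$
in the disc of radius $1/4$ about $c$ and apply $P_\theta$. Away from $c$ the
result is $O(1/d(\cdot,c))$, which is bounded in $L^{3/2}$. So we can correct it
by solving a Dirichlet problem in $W^{2,3/2}\subset L^\infty$.

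Give each hole $D$ of level $j$ the weight
$\varpi_D=4/\log r_j^{-1}=4\cdot2^{-11j}$. The total weight is
$\varpi=96\cdot2^{-j_0}$. Let
\[
q_J:=\sum_{{\rm level}(D)\le J}\varpi_D\Gamma_{c_D},\qquad
h:=\cos\frac x2+\frac12-q_J .
\]
Assume $C_1\varpi\le1/100$. Then $q_J\ge-1/100$ everywhere, and $q_J\ge3$ on the
holes of level at most $J$. Hence $h\le1.51$, and $h<0$ on these holes and near
$|x|=5$. On $\{h>0\}$ we have $\cos(x/2)>-0.51$, and so
\[
P_x\Bigl(\cos\frac x2+\frac12\Bigr)=\frac34\cos\frac x2+\frac12>0.11 .
\]
Since $P_\theta q_J=0$ there, $P_\theta h\ge1/10$ on $\{h>0\}$ if $\ve_0$ is
small.

Put $g=h+h^2/100$ on $\{h>0\}$, and $g=0$ elsewhere. On $\{h>0\}$ we have
\[
P_\theta(h^2)=2hP_\theta h+2|\nabla h|^2-|\nabla\theta|^2h^2\ge2|\nabla h|^2-5
\]
and $|\nabla g|\le1.04|\nabla h|$. This gives (i) and (ii).

On the circle $\{|\zeta|=r\}$ we have, for all $J$,
\[
q_J\le\sum_D\varpi_D\Bigl(C_1+\bigl|\log|d(0,c_D)-r|\bigr|\Bigr).
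\]
The mean of the right side over $r\in[1/10,1/5]$ is at most $C\varpi$. If $j_0$
is large, there is therefore an $r$ for which it is at most $1/10$. This gives
(iii).
\end{proof}

\subsection{The family of hypersurfaces}
Put $Y:=\{(\zeta,t,z);\ |x|<5,\ |t|<1,\ |z|<\eta\}$. By the coordinate $\rho$,
we identify $Y\times(-\eta,\eta)$ with an open subset of $\cU$. For a constant
$t_0\in(0,1/10]$ and for $\lambda>0$, define on $Y$
\[
G_\lambda:=\lambda\bigl(g(\zeta)-\phi(t)\bigr)-E|z|^2,\qquad
\phi(t):=3\sqrt{t^2+t_0^2}.
\]
We have $G_\lambda\le2\lambda$. If $2\lambda<\eta^2$, then $\{G_\lambda\ge0\}$
is a compact subset of $Y$. It lies over $\{g>0\}$, so $G_\lambda$ is smooth
near it.

\begin{lem}\label{lem_concave}
There are $t_0$ and $\lambda_0\in(0,\eta^2/2)$ such that the following holds if
$\ve_0$ is small enough. Let $J\ge j_0$, $0<\lambda\le\lambda_0$ and
$0\le\ve\le\lambda/1000$, and put $\varrho=\rho-G_\lambda+\ve$. At every point of
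$\{\varrho=0\}$ where $G_\lambda>0$ and $\nu\le\lambda/1000$, there is $V$ with
$V\varrho=0$ and $\cL_\varrho(V)<0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem_levi} with $F_0=\psi-\lambda g+\ve$, $F_1=\lambda\phi$ and
$\kappa=2$, to the vector with $V\zeta=1$ and $\Xi(V)=0$. At the point
considered, $0<g-\phi\le2$ and $E|z|^2\le2\lambda$. Also $|t+FF_1'|\le2$, so
$\nu+(t+FF_1')\mu\le2\nu$. By \eqref{eq_Vt},
\[
|Vt|\le|t|+2\ve_0+\lambda(3+|\nabla g|).
\]
The function $\phi$ satisfies
\[
0\le\phi-t\phi'\le3t_0,\qquad t^2\phi''\le3t_0,\qquad 0\le\phi''\le3/t_0 .
\]
Hence \eqref{eq_levi} and Lemma \ref{lem_sub} (ii) give, with an absolute
constant $C$,
\[
\frac{\cL_\varrho(V)}\lambda\le\frac{2\nu+2\ve}\lambda+12\cdot10^{-6}
+Ct_0+\frac{C\ve_0^2}{t_0}
-\Bigl(\frac1{60}-\frac{C\lambda^2}{t_0}\Bigr)(1+|\nabla g|^2).
\]
The first term on the right is at most $1/250$. The right side is negative if we
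choose first $t_0$, and then $\lambda_0$ and $\ve_0$, small enough.
\end{proof}

We also require $\ve_0\le\lambda_0/100$. Put $\ve_1=\lambda_0/1000$ and
\[
Z:=\{|x|\le5,\ |t|\le1,\ |z|^2\le2\lambda_0,\ -\lambda_0\le\rho\le-\ve_1\}.
\]
This is a compact subset of $\Omega$ that does not depend on $J$.

\subsection{Proof of Theorem \ref{thm_ext}}
Let $f\in\cO(\Ob)$. For $m\in Y$, let $R_f(m)$ be the supremum of the numbers
$R\in(0,\eta)$ such that $f$ continues analytically along the segment
$\{m\}\times[0,R]$. A continuation along a closed segment is holomorphic in a
tube around it, and so it provides the continuation along all nearby segments.
Hence $R_f$ is lower semicontinuous, and $f$ extends to a holomorphic function
on the open set
\[
O:=\{(m,\rho);\ m\in Y,\ -\eta<\rho<R_f(m)\}.
\]
We denote the extension again by $f$. Since $f$ is holomorphic near $\Ob$, there
is $\lambda_f\in(0,\lambda_0]$ with $R_f\ge3\lambda_f$ on $Y$. By
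\eqref{eq_small}, we can choose $J$ such that $\nu\le\lambda_f/1000$ outside the
holes of level at most $J$. We use $g=g_J$. By Lemma \ref{lem_sub} (i),
$\nu\le\lambda_f/1000$ wherever $G_\lambda>0$.

\smallskip
\noindent{\bf (I) We have $R_f>G_{\lambda_0}$ on $Y$.}
Otherwise the set of $(\lambda,m)\in(0,\lambda_0]\times Y$ with
$G_\lambda(m)\ge R_f(m)$ is nonempty. It is compact, and $\lambda>\lambda_f$ on
it. Take a point $(\lambda,m)$ of this set with the least $\lambda$. Then
$G_\lambda\le R_f$ on $Y$, with equality at $m$. Near the point
$(m,R_f(m))$, the set $\{\rho<G_\lambda\}$ is thus contained in $O$. By Lemma
\ref{lem_concave} with $\ve=0$ and Fact \ref{fact_levi}, $f$ extends to a
neighborhood of this point. Since $R_f(m)\le2\lambda_0<\eta$, this contradicts
the definition of $R_f(m)$.

\smallskip
\noindent{\bf (II) A bound for the extension.}
By (I), the compact set
\[
\mathcal C:=\{(m,\rho);\ -\ve_1\le\rho\le G_{\lambda_0}(m)-\ve_1\}
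\]
lies in $O$. Through each point of $\mathcal C$ with $\rho>-\ve_1$ there passes
a nonconstant analytic disc contained in $\mathcal C$. This is clear at interior
points. On the upper boundary it follows from Lemma \ref{lem_concave} with
$(\lambda,\ve)=(\lambda_0,\ve_1)$ and Fact \ref{fact_levi}. Hence every strictly
plurisubharmonic function on $O$ attains its maximum over $\mathcal C$ on
$\mathcal C\cap\{\rho=-\ve_1\}\subset Z$. We apply this to $|f|^2$ plus a small
multiple of the squared Euclidean norm, and pass to the limit. We obtain
\begin{equation}\label{eq_bound}
\sup_{\mathcal C\cup Z}|f|=\sup_Z|f| .
\end{equation}

\smallskip
\noindent{\bf (III) Filling in the holes.}
Let $r$ be as in Lemma \ref{lem_sub}, and put
\[
\Pi':=\{(w,z);\ |w|<\lambda_0/4,\ |z|^2<\lambda_0/100\},\qquad
\Pi:=\{|\zeta|<r\}\times\Pi'.
\]
For $|\zeta|\le r$ and $(w,z)\in\Pi'$ we have $|t|\le1/10$ and
$|\rho|\le\lambda_0/2$. If $|\zeta|=r$, then $g-\phi\ge9/10$ by Lemma
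\ref{lem_sub} (iii), so $G_{\lambda_0}-\ve_1\ge\lambda_0/2$. Therefore
$\{|\zeta|=r\}\times\Pi'\subset\mathcal C\cup Z$, and
\[
\tilde f(\zeta,w,z):=\frac1{2\pi i}\int_{|\xi|=r}\frac{f(\xi,w,z)}{\xi-\zeta}\,d\xi
\]
is holomorphic on $\Pi$.

For $|\zeta|\le r$ we have $|\theta|\le1/4$. So if $w$ is close to
$-\lambda_0/8$ and $|z|^2<\lambda_0/100$, then $\rho<0$ on the whole disc
$\{|\zeta|\le r\}\times\{(w,z)\}$, and $\tilde f=f$ in its interior. The set
$\Pi\cap\Omega$ is connected, since its fiber over each $(\zeta,z)$ is convex
and contains $w=-\lambda_0/8$. Hence $\tilde f=f$ on $\Pi\cap\Omega$.

At $(\zeta,z)=(0,0)$, the function $\rho$ is negative for $w=-\lambda_0/8$ and
positive for $w=\lambda_0/8$. So we can choose a ball
$B\subset\Pi\cap\{|\zeta|<r/2\}$ centered at a point of $b\Omega$. It does not
depend on $f$. By \eqref{eq_bound} and the Cauchy integral,
$\sup_B|\tilde f|\le2\sup_Z|f|$. Applying this inequality to $f^k$ and letting
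$k\to\infty$, we get $\sup_B|\tilde f|\le\sup_Z|f|$. \qed

\end{document}
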